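# The critical Ising model in three dimensions has no Gaussian scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the magnetisation field of the critical nearest-neighbour Ising model on $\mathbb Z^3$ cannot converge to a non-zero Gaussian field, under any normalisation. We adapt an argument by contradiction that Hutchcroft developed for long-range percolation. His flow in the interaction range is replaced by a flow that deletes random-current clusters.

## 1. Introduction

Consider the nearest-neighbour Ising model on $\mathbb Z^3$ at $\beta=\beta_c$. Write $G(x)=\langle\sigma_0\sigma_x\rangle$, $\sigma(f)=\sum_x f(x)\sigma_x$ and $f_L=f(\cdot/L)$.

**Theorem 1.** *Let $a_L>0$. Suppose that, for every $f\in C_c^\infty(\mathbb R^3)$, the variables $a_L\sigma(f_L)$ converge in law as $L\to\infty$ to a variable $\Phi(f)$, and that these limits are not all zero. Then $\Phi(f)$ has strictly negative fourth cumulant for every non-zero $f\ge0$. In particular, $\Phi$ is not Gaussian.*

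We deduce this from a result that assumes only regularity of the two-point function:

**(R)** $G(x)\asymp s(|x|\vee1)$ for a positive, continuous, regularly varying function $s$.

For example, (R) holds if $G(x)\asymp|x|^{-1-\eta}$ for some $\eta$.

**Theorem 2.** *Let $S_L$ be the sum of the spins in a cube of side $L$. Under (R),*
$$\limsup_{L\to\infty}\Big(3-\frac{\langle S_L^4\rangle}{\langle S_L^2\rangle^2}\Big)>0.$$

We do not prove that a scaling limit exists, and we do not exclude Gaussian limits along subsequences.

**Previous results.** Scaling limits are Gaussian for $d\ge5$ (Aizenman [A], Fröhlich [F]) and for $d=4$ (Aizenman and Duminil-Copin [ADC]). Panis [P] extended this to reflection positive models of effective dimension at least four. In $d=2$ the limit is non-Gaussian [A, CGN].

Non-Gaussianity in $d=3$ is stated as open in [P] and is supported by the numerical conformal bootstrap [RSZ]. The transition is known to be continuous [ADS]. Duminil-Copin and Panis [DP] proved that the bubble diagram diverges, and that $\eta\le1/2$ if $\eta$ exists. The bubble also diverges in $d=4$, so this does not decide the question. To my knowledge, even convergence to the massless free field had not been excluded in $d=3$.

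**Method.** Hutchcroft [H, §II.4] assumes for contradiction that large clusters interact weakly. He uses a universal tightness theorem to derive mean-field differential equations along a flow, and shows that these force a moment to grow too fast in low dimension.

We follow this scheme. Lemma 4 replaces universal tightness, Proposition 7 gives the mean-field equation, and Section 7 gives the growth contradiction when $\eta<1/2$. Section 6 uses the same flow to treat $\eta\ge1/2$.

## 2. Finite-volume tools

We use the sup norm, with lattice balls $B_L(a)$ and $B_L=B_L(0)$. Sets are identified with their indicators. For a finite $D\subset\mathbb Z^3$ with free boundary conditions, put
$$G_D(a,b)=\langle\sigma_a\sigma_b\rangle_D,\qquad V_D=-u_4^D,\qquad \Delta_O=G_D-G_{D\setminus O}.$$
Here $u_{2k}$ denotes the Ursell function (joint cumulant). The kernels $G_D,V_D$ are zero if an argument lies outside $D$. They are extended multilinearly to functions, as in $G_D(a,f)$ and $V_D(a,f^3)=V_D(a,f,f,f)$. We also write $G_Df=G_D(\cdot,f)$. Their infinite-volume limits are $G$ and $V$.

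We use the following known facts.

* **(F1)** Correlations increase with the couplings (Griffiths). For $f\ge0$, $\langle\sigma(f)^{2k}\rangle\le(2k-1)!!\langle\sigma(f)^2\rangle^k$ [N].
* **(F2)** For $x\neq0$, $c|x|^{-2}\le G(x)\le C|x|^{-1}$ [S, FSS]. If $|y|\ge3|x|$, then $G(y)\le G(x)$ [MM]. For $\beta<\beta_c$, the Fourier transform of the two-point function is non-increasing in each $|k_i|$ on $[-\pi,\pi]^3$ [ADC, §5].
* **(F3)** $\langle e^{\sigma(h)}\rangle_D\ne0$ if $\operatorname{Re}h(x)>0$ for all $x$ [LY].
* **(F4)** On any finite graph with ferromagnetic pair couplings, $(-1)^{k-1}u_{2k}$ is non-negative and non-decreasing in every coupling, with repeated arguments allowed [CJN]. In particular, $0\le V_D\le V$.

### Random currents

A current $\mathbf n$ on $D$ has weight $\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$. Its sources are its vertices of odd degree. Let $W^{S,S'}$ be the resulting measure on $\mathbf n_1+\mathbf n_2$, where $\mathbf n_1,\mathbf n_2$ have sources $S,S'$, normalised to have mass $\langle\sigma_S\rangle_D\langle\sigma_{S'}\rangle_D$. Lists of sources are read modulo 2.

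Write $\mathbb P_D=W^{\emptyset,\emptyset}$ and $W^{ab}=W^{ab,\emptyset}$. The cluster of $v$ is $\mathcal C(v)$. Under $W^{ab}$ we put $\mathcal C=\mathcal C(a)$, and we set $W^{fg}=\sum_{a,b}f(a)g(b)W^{ab}$.

We use two standard properties [A, ADC].

* *Switching:* on $\{x\leftrightarrow y\}$, adding $x,y$ to both source lists does not change the measure.
* *Factorisation:* after conditioning on the clusters of given vertices, the remainder is a double current on their complement, with the remaining sources.

**Lemma 3.** *The following hold in any finite $D$.*

*(a) $\mathbb E_D\Delta_{\mathcal C(v)}(a,b)=W^{ab}(v\in\mathcal C)=G_D(a,v)G_D(v,b)$. Hence $\Delta_O(a,b)\le\sum_{v\in O}G_D(a,v)G_D(v,b)$.*

*(b) $W^{ab}(x,z\in\mathcal C)\le G_D(a,x)G_D(x,z)G_D(z,b)+G_D(a,z)G_D(z,x)G_D(x,b)$. Hence, for $w\ge0$,*
$$G_D(a,b)\ge2\sum_zw(z)\Big[G_D(a,z)-\sum_xG_D(a,x)w(x)G_D(x,z)\Big]G_D(z,b).\tag{1}$$

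*(c) $V_D(a,b,c,d)=2W^{ab}[\Delta_{\mathcal C}(c,d)]\le2G_D(a,b)G_D(c,d)$.*

*(d) With $\Theta_D(v,g)=W^{gg}[\Delta_{\mathcal C}(v,g)^2]$,*
$$\mathbb E_D\big[V_D(g^4)-V_{D\setminus\mathcal C(v)}(g^4)\big]=4G_D(v,g)V_D(v,g^3)-6\Theta_D(v,g).$$

*Proof.* Parts (a)–(c) are essentially in [A, ADC]. Factorisation gives $\mathbb E_DG_{D\setminus\mathcal C(v)}(a,b)=W^{ab}(v\notin\mathcal C)$, and switching gives the identity in (a). The bound follows by deleting the points of $O$ one at a time.

The left side of (b) equals
$$G_D(a,x)G_D(x,b)-\mathbb E_D\big[G_{D\setminus\mathcal C(z)}(a,x)G_{D\setminus\mathcal C(z)}(x,b)\big],$$
which is bounded using (a). For (1), integrate $1\ge2X-X^2$ with $X=\sum_{z\in\mathcal C}w(z)$.

Aizenman's identity states that
$$V_D(a,b,c,d)=2W^{ab,cd}(a\leftrightarrow c)=2W^{abcd,\emptyset}(a,b,c,d\text{ are connected}).$$
Factorisation gives (c).

For (d), sum $W^{abcd,\emptyset}$ against $g^{\otimes4}$. Let $X_1$ be the weight of the event that $a,b,c,d,v$ are connected. Let $X_2$ be the weight of the event that $a,b,v$ lie in one cluster and $c,d$ in another. The left side of (d) is $2X_1$. Switching on $\{v\leftrightarrow a\}$ gives
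$$X_1+3X_2=G_D(v,g)\big[3G_D(v,g)G_D(g,g)-V_D(v,g^3)\big].$$
Conditioning on $\mathcal C(c)$ and using (a) and (c) gives
$$X_2=W^{gg}[G_{D\setminus\mathcal C}(v,g)^2]=G_D(g,g)G_D(v,g)^2-G_D(v,g)V_D(v,g^3)+\Theta_D(v,g).$$
Eliminate $X_2$. ∎

The next lemma says that, when $\sigma(f)$ is nearly Gaussian, deleting one cluster barely changes its variance.

**Lemma 4.** *If $f\ge0$ and $\theta^4V_D(f^4)\le1$, then*
$$W^{ab}\big[e^{\theta^2\Delta_{\mathcal C}(f,f)}-1\big]\le3\theta^2G_D(a,f)G_D(b,f).$$

*Proof.* By (F3) and Hadamard factorisation,
$$Z_D(\zeta):=\langle e^{\zeta\sigma(f)}\rangle_D=\prod_j(1+\zeta^2/y_j^2),\qquad y_j>0.$$
Thus $V_D(f^4)=12\sum_jy_j^{-4}$, and $\theta^2/y_j^2<1/3$ for all $j$.

Let $m_a(\zeta)=\langle\sigma_a\rangle_{\zeta f}$ be the magnetisation in the field $\zeta f$. By (F3) and Hurwitz's theorem, $\cosh h+m_a(\zeta)\sinh h\ne0$ when $\operatorname{Re}\zeta,\operatorname{Re}h>0$. So $\operatorname{Re}m_a\ge0$ on the right half-plane. Since $m_a$ is odd, real and meromorphic, its Herglotz representation is
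$$m_a(\zeta)=c_0\zeta+\sum_j\frac{c_j\zeta}{1+\zeta^2/y_j^2},\qquad c_j\ge0,\qquad c_0+\sum_jc_j=G_D(a,f).$$
Therefore $|m_a(i\theta)|\le\frac32\theta G_D(a,f)$.

By switching with a ghost vertex, the truncated two-point function is the weight of currents with sources $a,b$ whose cluster avoids the ghost. Factorisation and analytic continuation give
$$\langle\sigma_a;\sigma_b\rangle_{i\theta f}=W^{ab}\big[(Z_{D\setminus\mathcal C}(i\theta)/Z_D(i\theta))^2\big].$$
This identity is also Lemma 1 of the erratum to [CJN].

Now apply (F4) termwise to $-\log Z_D(i\theta)=\sum_k|u_{2k}^D(f^{2k})|\theta^{2k}/(2k)!$. Comparing $D$ with $D\setminus\mathcal C$ shows that the squared ratio above is at least $e^{\theta^2\Delta_{\mathcal C}(f,f)}$. Differentiating in a coupling between $a$ and $b$ gives $\langle\sigma_a\sigma_b\rangle_{i\theta f}\le G_D(a,b)$. Hence
$$W^{ab}\big[e^{\theta^2\Delta_{\mathcal C}(f,f)}\big]\le G_D(a,b)+|m_a(i\theta)m_b(i\theta)|.\qquad∎$$

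## 3. Theorem 2 implies Theorem 1

Covering by translates and using Minkowski's inequality shows that $G(f_L,f_L)\lesssim L^3G(0,B_L)$ for every $f\in C_c^\infty$. The reverse bound holds for large $L$ if $f\ge0$ is non-zero. Fix such an $f$ that is radially non-increasing, and put $v(L)=G(f_L,f_L)$.

For non-negative test functions, tightness, (F1) and the Paley–Zygmund inequality bound the normalised variances. Then (F1) gives convergence of second and fourth moments. Since the limit is non-zero, $a_L^2v(L)\asymp1$.

Testing with $f(\cdot/t)$ shows that $v(tL)/v(L)$ has a positive limit for each $t>0$. Also, $v$ is monotone, and $v(L+1)/v(L)\to1$ by Minkowski's inequality. So $v$ is regularly varying, even if convergence is assumed only along integers.

By (F2), the index of $v(L)/L^3\asymp G(0,B_L)$ is at least 1. Choose $T$ such that $G(0,B_{TL})\ge2G(0,B_{3L})$ for large $L$. For $|x|=L$, (F2) gives
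$$\frac{G(0,B_{3L})}{|B_{TL}|}\le G(x)\le\frac{G(0,B_{L/3})}{|B_{L/3}|}.$$
Thus (R) holds with $s(L)=v(L)/L^6$.

Any non-zero test function $f\ge0$ is bounded below on some cube, and $V\ge0$ pointwise. So if $\Phi(f)$ had zero fourth cumulant, the quantity in Theorem 2 would tend to zero. ∎

## 4. A mean value inequality

Assume (R) from now on. Put $\chi(L)=L^3s(L)$ and $\Sigma(L)=L^3\chi(L)$. Let $\alpha$ be the index of $\chi$, so that $\alpha=2-\eta$. By (F2), $1\le\alpha\le2$.

We freely use Potter's bounds: for $L\ge\ell\ge1$ and any $\varepsilon>0$, the ratio $\chi(L)/\chi(\ell)$ lies between constant multiples of $(L/\ell)^{\alpha\pm\varepsilon}$.

If $x$ lies in a cube $S$ of side $L$, then $G(x,S)\asymp\chi(L)$. If $0\le\varphi\le1$ and $\sum\varphi\le L^3$, then $G(x,\varphi)\lesssim\chi(L)$ for all $x$. In particular,
$$0\le\varphi\le1,\quad\sum\varphi\le\xi\rho^3,\quad\rho^{-3}\le\xi\le1\quad\Longrightarrow\quad\|G\varphi\|_\infty\lesssim\xi^{1/4}\chi(\rho).\tag{2}$$

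For a finite union $Q$ of cubes $k+[0,1)^3$, $k\in\mathbb Z^3$, put $Q_\rho=\rho Q\cap\mathbb Z^3$. Define
$$\lambda(L)=V\big((\mathbf 1_{[0,L)^3})^4\big)/\Sigma(L)^2,\qquad\bar\lambda(L)=\sup_{L'\ge L}\lambda(L').$$
To prove Theorem 2, **we assume for contradiction that $\lambda(L)\to0$.**

The *defect* of $D$ at the point $a$ and scale $\ell$ is
$$\delta_D(a,\ell)=(G-G_D)(a,B_\ell(a))/\chi(\ell).$$

**Lemma 5.** *For every $\varepsilon\in(0,\frac14)$ there is $C_\varepsilon\ge1$ with the following property. For $\ell\ge C_\varepsilon$ there is a signed kernel $p$ supported in $B_\ell$, with*
$$\textstyle\sum p\ge1-\varepsilon,\qquad\sum|p|\le4,\qquad|p|\le C_\varepsilon\ell^{-3}.$$
*Write $PF(a)=\sum_zp(z)F(a+z)$. For every $D$, and every $F=G_Dg$ with $g\ge0$:*

*(a) $PF(a)-F(a)\le C_\varepsilon\|F\|_\infty\delta_D(a,\ell)$.*

*(b) For $\rho\ge\ell$, $\operatorname{avg}_{Q_\rho}|PF-F|\le C_Q\|F\|_\infty\big(\varepsilon+\ell/\rho+C_\varepsilon\operatorname{avg}_{Q_\rho}\delta_D(\cdot,\ell)\big)$.*

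*Moreover:*

*(c) For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, when $1/\varepsilon'\le\ell\le\varepsilon'\ell'$,*
$$\delta_D(a,\ell)\le\varepsilon'\ \text{ and }\ \operatorname{avg}_{B_\ell(a)}\delta_D(\cdot,2\ell')\le\varepsilon'\quad\Longrightarrow\quad\delta_D(a,\ell')\le\varepsilon.$$

*Proof.* As in the mixing argument of [ADC], we count points of a cluster on many scales. Let
$$w(z)=c_n\mathbf 1(2^{-n}\ell\le|z|\le\ell)/\chi(|z|),$$
where $c_n\asymp1/n$ makes $\mu(z)=G(z)w(z)$ a probability measure. Put $p=2\mu-2w\cdot(\mu*G)$. Then
$$\sum w\cdot(\mu*G)=\sum_z\mu(z)\sum_yG(y)w(z+y).$$

Fix a large $T$. The terms with $|y|<T|z|$ contribute $O_T(1/n)$ to the inner sum, as one sees by splitting at $|y|=|z|/2$. For $|y|\ge T|z|$, regular variation gives $\chi(|y|)/\chi(|z+y|)\le1+\varepsilon/2$. These terms therefore contribute at most $(1+\varepsilon/2)\mu\{y:|y|>|z|\}+O(1/n)$.

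Since $\mu\otimes\mu(|y|>|z|)\le\frac12$, the total is at most $(1+\varepsilon)/2$ for large $n$. This gives the bounds on $\sum p$ and $\sum|p|$. The pointwise bound follows from (R).

For (a), use (1) with $w(\cdot-a)$, sum against $g(b)$, and replace $G_D$ by $G$ inside the brackets. The error is at most $2\|w\|_\infty\|F\|_\infty\chi(\ell)\delta_D(a,\ell)$.

For (b), note that $\operatorname{avg}_{Q_\rho}(PF-F)\ge-C_Q\|F\|_\infty(\varepsilon+\ell/\rho)$. Combine this with (a) and $|x|=2x_+-x$.

For (c), apply (a) with a parameter $\varepsilon_1$ to $g=B_{\ell'}(a)$. By (2), $Gg$ varies by $O(\varepsilon'^{1/4}\chi(\ell'))$ on $B_\ell(a)$. This gives
$$\delta_D(a,\ell')\lesssim\varepsilon_1+\varepsilon'^{1/4}+C_{\varepsilon_1}\varepsilon'.$$
Choose $\varepsilon_1$ and then $\varepsilon'$. ∎

## 5. The cluster deletion flow

Let $\nu\ge0$ be a function on $\mathbb Z^3$. Sample a current from $\mathbb P_D$. Independently, give each vertex $v$ a Poisson clock of rate $\nu(v)$, and delete $\mathcal C(v)$ when it rings. Let $D_t$ be the set remaining at time $t\in[0,1]$, and write $G_t=G_{D_t}$.

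By factorisation, the current in $D_t$ has conditional law $\mathbb P_{D_t}$. So $(D_t)$ is a Markov process. By Lemma 3(a),
$$\text{the drift of }G_t(a,b)\text{ is }-\sum_vG_t(a,v)\nu(v)G_t(v,b).\tag{3}$$
This is the Riccati equation familiar from stochastic localisation [E].

Whenever we start from a box $\Lambda$, estimates are understood in the limit superior $\Lambda\uparrow\mathbb Z^3$, taken before all other limits. In this limit $\delta_\Lambda\to0$.

**Lemma 6.** *Let $0<\alpha'<\min(\alpha,3-\alpha)$, $1\le\ell\le\rho$ and $\nu=M\mathbf 1_U/\chi(\rho)$. Suppose either that $|U|\lesssim\rho^3$, or that $\alpha<2$ and $|U\cap B_L(x)|\lesssim\rho L^2$ for all $x$ and $L\ge\rho$. Then*
$$\mathbb E\delta_{D_1}(a,\ell)-\delta_D(a,\ell)\lesssim M(\ell/\rho)^{\alpha'}.$$

*Proof.* By (3), the left side is at most $M/\chi(\rho)$ times
$$\sum_{v\in U}G(a,v)G(v,B_\ell(a))/\chi(\ell).$$
Points within distance $2\ell$ of $a$ contribute $O(\chi(\ell))$. A point at distance $L>2\ell$ contributes $O(s(L)^2/s(\ell))$. So a dyadic shell of radius $L\le\rho$ contributes $O(\chi(L)s(L)/s(\ell))$. By the hypothesis on $U$, all points beyond distance $\rho$ together contribute $O(\chi(\rho)s(\rho)/s(\ell))$. Sum using Potter's bounds. ∎

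The value $\alpha'=1/2$ is always allowed. Below, $\bar\delta_D(v,\ell)$ denotes an average of $\delta_D(\cdot,\ell)$ against a probability measure that may depend on $v$ and the parameters, but not on $D$.

**Proposition 7.** *Fix $Q$ and $M\ge1$. For integer $\rho$, run the flow with $\nu=M\mathbf 1_{Q_\rho}/\chi(\rho)$.*

*(i) Let $f$ be bounded with compact support, and start from $\Lambda$. As $\rho\to\infty$,*
$$\sup_{t\le1}\operatorname{avg}_{v\in Q_\rho}\mathbb E\big|G_t(v,f_\rho+t\nu Gf_\rho)-G(v,f_\rho)\big|=o(\chi(\rho)).$$

*(ii) Let $Q=[0,1)^3$. There are constants $C_0$, independent of $M$, and $C_M$ such that the following holds. For every sufficiently small $\omega>0$, all $\rho\ge\rho_0(M,\omega)$, and every $D$ and $y$,*
$$\mathbb EG_1(y,Q_\rho)\le\sum_{v\in Q_\rho}G_D(y,v)\Big[\frac{C_0}M+C_0\bar\delta_D(v,2\rho)+C_M\bar\delta_D(v,\omega\rho)\Big].$$

*Proof.* By linearity we may take $f\ge0$. For (ii), take $f=\mathbf 1_Q$. Write $\chi=\chi(\rho)$, and let $A$ denote constants depending only on $Q,M,f$.

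Fix $\varepsilon$, take $\omega$ with $C_\varepsilon\omega^{1/2}\le\varepsilon$, and let $P$ be given by Lemma 5 at scale $\ell=\omega\rho$. Define
$$h=(PG_Df_\rho)_+,\qquad g_t=f_\rho+t\nu h,\qquad F_t=G_tg_t,$$
$$\Omega_t=PF_t-F_t,\qquad\mathcal E_t=PF_t-PF_0.$$
Then $0\le g_t\le A$, and $h,F_t,|\Omega_t|\le A\chi$. Since $F_t\ge0$,
$$(h-F_t)_+\le|\mathcal E_t|+(\Omega_t)_+,\qquad|h-F_t|\le|\mathcal E_t|+|\Omega_t|+|\Omega_0|.\tag{4}$$
By (3),
$$\text{the drift of }F_t(a)\text{ is }\sum_vG_t(a,v)\nu(v)(h-F_t)(v).\tag{5}$$

*Regularity.* Put $d(v)=\delta_D(v,\ell)$, $\bar d=\operatorname{avg}_{Q_\rho}d$ and $\xi=\varepsilon+C_\varepsilon\bar d$. Lemmas 5 and 6 give
$$\mathbb E\,\Omega_t(v)_+\le A\chi(\varepsilon+C_\varepsilon d(v)),\qquad\operatorname{avg}_{Q_\rho}\mathbb E|\Omega_t|\le A\chi\xi.$$
By (2), it follows that $\|G(\nu\,\mathbb E|\Omega_t|)\|_\infty\le A\chi\xi^{1/4}$.

*Fluctuations.* Let $H$ be a ball of radius $A\rho$ containing the supports of $g_t$ and of $p(\cdot-a)$ for all $a\in Q_\rho$. Lemma 4 with both sources at $v$ gives, in any subgraph,
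$$\mathbb E\,\Delta_{\mathcal C(v)}(H,H)^2\le6V(H^4)^{1/2}G(v,H)^2=o(\rho^3\chi^3),$$
because $\lambda\to0$. A ring at $v$ changes $PF_t(a)$ by $O(\rho^{-3})\Delta_{\mathcal C(v)}(H,H)$, and the total rate is $O(\rho^3/\chi)$. So the martingale part of $\mathcal E_t(a)$ has variance $o(\chi^2)$, uniformly in $D$ and $a\in Q_\rho$.

*Gronwall's inequality.* Let $e(t)=\sup_{a\in Q_\rho}\mathbb E|\mathcal E_t(a)|/\chi$. By (4), (5) and $\sum|p|\le4$, for large $\rho$ we have $e(t)\le A\xi^{1/4}+A\int_0^te$. Thus $e(t)\le A\xi^{1/4}$. Using (4) again, for $v\in Q_\rho$,
$$\begin{aligned}\mathbb E(h-F_t)_+(v)&\le A\chi\big(\varepsilon^{1/4}+C'_\varepsilon(d(v)+\bar d)\big),\\ \operatorname{avg}_{Q_\rho}\mathbb E|h-F_t|&\le A\chi\big(\varepsilon^{1/4}+C'_\varepsilon\bar d\big).\end{aligned}\tag{6}$$

*Proof of (i).* Here $\bar d\to0$ and $F_0\to Gf_\rho$. By (6) at $t=0$, replacing $h$ by $Gf_\rho$, also inside $g_t$, costs at most $A\chi\varepsilon^{1/4}$ on average. Since $\varepsilon$ is arbitrary, (i) follows from (6).

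*Proof of (ii).* Choose $\varepsilon$ with $AM\varepsilon^{1/4}\le1$. By (5), (6) and $G_t\le G_D$,
$$\frac M\chi\,\mathbb E\sum_{v\in Q_\rho}G_1(y,v)h(v)\le\mathbb EF_1(y)\le\sum_{v\in Q_\rho}G_D(y,v)\big[2+C_M\bar\delta_D(v,\omega\rho)\big].$$
For small $\omega$, (2) gives $PGf_\rho\ge c\chi$ on $Q_\rho$. Hence $h(v)\ge c\chi-C\chi\bar\delta_D(v,2\rho)$, with $c,C$ independent of $M$. Substituting this bound proves (ii). ∎

## 6. The case $\alpha\le3/2$

We show that the limiting covariance has a Markov property, which is impossible for these $\alpha$.

Let $Q=[-2,2)^3\setminus[-1,1)^3$ and $R=2^k$. Let $Y,Y'\ge0$ be continuous and compactly supported, with $Y$ supported inside the shell $Q$ and $Y'$ outside it.

### Step 1. Deleting clusters screens the shell

We claim that, for the flow started from $\Lambda$ with $\nu=M'\mathbf 1_{Q_R}/\chi(R)$,
$$\lim_{M'\to\infty}\limsup_{k\to\infty}\frac{\mathbb EG_1(Y_R,Y'_R)}{\Sigma(R)}=0.\tag{7}$$

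Choose $b$ uniformly from $\{R,\dots,2R-1\}$. Put $\rho_j=2^{-j}R$, $b_j=\rho_j\lfloor b/\rho_j\rfloor$ and
$$U_j=\mathbb Z^3\cap\big([-b_j-\rho_j,b_j+\rho_j)^3\setminus[-b_j,b_j)^3\big).$$
These shells are nested, and $U_j$ is tiled by cubes of side $\rho_j$. Given $b_i$, the shell $U_j$ is uniform among $2^{j-i}$ shells partitioning $U_i$.

Let $D^0=\Lambda$. Obtain $D^j$ from $D^{j-1}$ by running the flow for unit time with rate $M\mathbf 1_{U_j}/\chi(\rho_j)$. Define
$$m_j=2^j\,\mathbb EG_{D^j}(Y_R,U_j)/\Sigma(R).$$
The law of $D^i$ depends on $b$ only through $b_i$. So $2^j\mathbb EG_{D^i}(Y_R,U_j)=m_i\Sigma(R)$ for $i\le j$, and $m_j\le m_0\lesssim1$.

Choose $\alpha'<\alpha$ and $\vartheta>0$ with $\alpha-1<\vartheta<\alpha'/2$. For $i\le j$ and $1\le\ell\le\rho_i$,
$$2^j\,\mathbb E\sum_{v\in U_j}G_{D^i}(Y_R,v)\bar\delta_{D^i}(v,\ell)\lesssim M\Sigma(R)\sum_{l=1}^i(\ell/\rho_l)^{\alpha'}m_{l-1}.\tag{8}$$
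To see this, write the defect as the sum of its non-negative increments over the stages $l\le i$. In the $l$-th term, bound $G_{D^i}$ by $G_{D^{l-1}}$. Then apply Lemma 6 conditionally on $b$ and $D^{l-1}$.

Now fix $n\ge1$ and condition on $b$ and $D^{j-n}$. Apply Proposition 7(ii) in $D^{j-n}$ to each cube of $U_j$, using only the stage-$j$ clocks in that cube. Ignoring the other clocks can only increase the two-point function. Choose $\omega$ with $C_M\omega^{\alpha'}\le1$. Then (8) gives
$$m_j\le\frac{C_0}Mm_{j-n}+CM\sum_{l=1}^{j-n}2^{-\alpha'(j-l)}m_{l-1},\qquad n\le j\le k_*.$$
Here $C$ is independent of $M$ and $n$, and $k_*=k-k_0(M)$ is chosen so that $\rho_{k_*}\ge\rho_0(M,\omega)$.

Take $M=2^{\alpha'n/2}$. If $m_i\le A2^{-\vartheta i}$ for all $i<j$, the right side is at most $C'2^{(\vartheta-\alpha'/2)n}A2^{-\vartheta j}$. Fixing $n$ large, induction gives
$$m_j\lesssim2^{-\vartheta j}\qquad(j\le k_*),$$
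uniformly in $k$.

By (3) and $\|GY'_R\|_\infty\lesssim\chi(R)$, there is $c>0$ such that
$$\mathbb E(G_{D^{j-1}}-G_{D^j})(Y_R,Y'_R)\lesssim\frac{\chi(R)}{\chi(\rho_j)}2^{-j}m_{j-1}\Sigma(R)\lesssim2^{-cj}\Sigma(R).$$
The last inequality uses $\vartheta>\alpha-1$.

The interaction is nearest-neighbour, so deleting $U_{k_*}$ disconnects the supports of $Y_R$ and $Y'_R$. Since $\rho_{k_*}$ is a constant, Lemma 3(a) likewise gives $\mathbb EG_{D^{k_*}}(Y_R,Y'_R)\lesssim2^{-ck_*}\Sigma(R)$. Summing,
$$\mathbb EG_{D^J}(Y_R,Y'_R)\lesssim2^{-cJ}\Sigma(R)\qquad(J\le k_*).$$
The total rate of the first $J$ stages is at most $M_J\mathbf 1_{Q_R}/\chi(R)$, with $M_J$ independent of $k$. This proves (7).

### Step 2. The Markov property

By (R), the functions $G(\lfloor Rx\rfloor)/s(R)$ are locally uniformly integrable. Pass to a subsequence along which they converge weakly to a function $\gamma$. Then $\gamma$ is positive definite and $\gamma(x)\asymp|x|^{\alpha-3}$.

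If $f$ is Riemann integrable with compact support, then $G(v,f_R)/\chi(R)-(\gamma*f)(v/R)\to0$ uniformly on $Q_R$. The required equicontinuity follows from (2).

Let $\mathcal H$ be the completion of the bounded compactly supported functions under $(f,f')_\gamma=\int f\,(\gamma*f')$. Let $\Pi$ be the orthogonal projection onto the closure $\mathcal H_Q$ of those supported in $Q$.

Let $\varphi$ minimise $\|Y'-\varphi\|_\gamma^2+\|\varphi\|_2^2/M'$ over $L^2(Q)$. Then $\varphi\to\Pi Y'$ in $\mathcal H$ as $M'\to\infty$, and
$$\varphi=M'\mathbf 1_Q\,\gamma*(Y'-\varphi).$$
Iterating Young's inequality shows that $\varphi$ is bounded, and hence continuous on $Q$.

Put $f=Y'-\varphi$, so that $f+M'\mathbf 1_Q\,\gamma*f=Y'$. By (3) and Proposition 7(i), the drift of $G_t(Y_R,f_R+t\nu Gf_R)$ has expectation $o(\Sigma(R))$. Therefore
$$\mathbb EG_1(Y_R,Y'_R)/\Sigma(R)\longrightarrow(Y,Y'-\varphi)_\gamma.$$
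By (7), $(Y,(1-\Pi)Y')_\gamma=0$. By linearity and density, we obtain an orthogonal decomposition
$$\mathcal H=\mathcal K_{\rm in}\oplus\mathcal H_Q\oplus\mathcal K_{\rm out},\tag{9}$$
where $\mathcal K_{\rm in}$ and $\mathcal K_{\rm out}$ are the closed images under $1-\Pi$ of the functions supported inside and outside the shell. Replacing $R$ by $2^{-i}R$ gives (9) for every shell $2^{-i}Q$, with the same $\gamma$.

### Step 3. The contradiction

We first show that the spectral measure $\mathsf m$ of $\gamma$ has a density satisfying
$$\hat\gamma(k)\gtrsim|k|^{-\alpha}.\tag{10}$$

The Fourier monotonicity in (F2) passes to distributional limits as $\beta\uparrow\beta_c$ and $R\to\infty$. So on each open orthant, $\mathsf m$ has a density that is non-increasing in every $|k_i|$.

Let $I(t_1,t_2,t_3)=\int e^{-\sum_ik_i^2/t_i^2}\,\mathsf m(dk)$. This is a constant times the average of $\gamma$ against a Gaussian with standard deviations of order $1/t_i$. Hence $I(t,t,t)\asymp t^{3-\alpha}$. The bound $\gamma(x)\lesssim|x_1|^{-1/2}|(x_2,x_3)|^{\alpha-5/2}$ gives $I(\varepsilon t,t,t)\lesssim\varepsilon^{1/2}t^{3-\alpha}$.

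It follows that the coordinate planes carry no mass. It also follows that, for a small fixed $\varepsilon$,
$$\mathsf m\{k:\ \varepsilon t\le|k_i|\le t/\varepsilon\text{ for all }i\}\gtrsim t^{3-\alpha}\qquad(t>0).$$
Monotonicity and reflection symmetry now give (10).

The rest is the classical locality argument for Gaussian Markov fields (cf. [Pi]). By (10), each $\phi\in C_c^\infty$ defines a vector $\phi^*\in\mathcal H$ with Fourier transform $\hat\phi/\hat\gamma$. It satisfies $(\phi^*,f)_\gamma=\int\phi f$.

If $\phi$ is supported inside one of our shells, then $\phi^*$ is orthogonal to the last two summands of (9), so $\phi^*\in\mathcal K_{\rm in}$. Likewise $\psi^*\in\mathcal K_{\rm out}$ if $\psi$ is supported outside it. Thus $\int\hat\phi\,\overline{\hat\psi}/\hat\gamma=0$.

The shells can be arbitrarily small, so the distribution with Fourier transform $1/\hat\gamma$ is supported at the origin. Hence $1/\hat\gamma$ is a polynomial. But a polynomial satisfying $0\le1/\hat\gamma\lesssim|k|^\alpha$ with $1\le\alpha\le3/2$ vanishes identically. This is impossible, since $\hat\gamma$ is finite almost everywhere.

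## 7. The case $\alpha>3/2$

We show that mean-field growth forces $\lambda$ to decay polynomially. We then show that polynomial decay is impossible.

### 7.1 Mean-field growth

Let $Q=[0,1)^3$, let $K\ge2$ be an integer, and put $M=K^\alpha$ and $\rho=Kr$. Run the flow from $\Lambda$ with $\nu=M\mathbf 1_{Q_\rho}/\chi(\rho)$. Let $f$ be the indicator of $Q$ or of one of its $K^3$ subcubes of side $1/K$. Put $g_t=f_\rho+t\nu Gf_\rho$.

**Lemma 8.** *For every $K$ and $\varepsilon>0$ there is $q_0>0$ such that, if $q\le q_0$, $L\ge1$, $\bar\lambda(L)\le q$ and $r\ge Lq^{-3}$, then*
$$\big|\mathbb EV_{D_1}(g_1^4)-V(f_\rho^4)\big|\le\big(\varepsilon\bar\lambda(r)+q^{4/3}\big)\Sigma(\rho)^2.$$

*Proof.* Write $\chi=\chi(\rho)$ and $\Sigma=\Sigma(\rho)$. Let $A$ denote constants depending only on $K$. By Lemma 3(d), the drift of $V_{D_t}(g_t^4)$ is
$$\sum_v\nu(v)\Big[4\big(G(v,f_\rho)-G_t(v,g_t)\big)V_{D_t}(v,g_t^3)+6\Theta_{D_t}(v,g_t)\Big].\tag{11}$$
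By (F4) and translation invariance, for $v\in Q_\rho$,
$$V_{D_t}(v,g_t^3)\le A\rho^{-3}V(B_{2\rho}^4)\le A\rho^{-3}\bar\lambda(r)\Sigma^2.\tag{12}$$
By Proposition 7(i), the first part of (11) has expectation $o(1)\bar\lambda(r)\Sigma^2$. It remains to bound $\Theta$.

Fix a small $\varepsilon_1$. Put $\ell=\omega\rho$ and $\ell_i=q^{2-i/10}\ell$ for $0\le i\le20$. Twenty applications of Lemma 5(c) give $\varepsilon_2=\varepsilon_2(\varepsilon_1)>0$ such that, for small $q$ and any $D'$, the bounds
$$\delta_{D'}(v,\ell_0)\le2\varepsilon_2,\qquad\operatorname{avg}_{B_{\ell_{i-1}}(v)}\delta_{D'}(\cdot,2\ell_i)\le2\varepsilon_2\quad(1\le i\le20)\tag{13}$$
imply $\delta_{D'}(v,\ell)\le\varepsilon_1/C_{\varepsilon_1}$.

Call $v$ *good* if $D_t$ satisfies (13) with $\varepsilon_2$ in place of $2\varepsilon_2$. Let $P$ be given by Lemma 5 for $(\varepsilon_1,\ell)$, and put $\Omega=PG_tg_t-G_tg_t$. By Lemmas 6 and 5(b), we can fix $\omega$, independently of $q$, such that
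$$\mathbb P(v\text{ is not good})\le\varepsilon_1,\qquad\operatorname{avg}_{Q_\rho}\mathbb E|\Omega|\le A\varepsilon_1\chi.\tag{14}$$

Now work in $D_t$, with the measure $W^{g_tg_t}$. Call $\mathcal C$ *exceptional* in either of two cases.

* $\Delta_{\mathcal C}(v,B_{\ell_0}(v))>\varepsilon_2\chi(\ell_0)$. By Markov's inequality, Lemma 3(c) and the symmetry of $V$, this event has weight at most
$$\frac{G(g_t,v)\,G(g_t,B_{\ell_0}(v))}{\varepsilon_2\chi(\ell_0)}\le\frac A{\varepsilon_2}\frac{s(\rho)}{s(\ell_0)}\Sigma=O(q^{3/2}\Sigma).$$
* $\Delta_{\mathcal C}(B_{3l}(v),B_{3l}(v))>q^{1/3}\Sigma(l)$ for some $l\in\{\ell_1,\dots,\ell_{20},\rho\}$. For small $q$ all these scales exceed $L$, so Lemma 4 applies with $\theta^2=cq^{-1/2}/\Sigma(l)$. This event has weight at most $Aq^{-1/2}e^{-cq^{-1/6}}\Sigma$.

Suppose that $v$ is good, $\mathcal C$ is not exceptional and $q$ is small. Deleting $\mathcal C$ increases each average in (13) by $O(q^{1/3-3/10})$, so $D_t\setminus\mathcal C$ satisfies (13). Also $|P\Delta_{\mathcal C}g_t(v)|\le\varepsilon_1\chi$. Lemma 5(a) in $D_t\setminus\mathcal C$ therefore gives
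$$\Delta_{\mathcal C}(v,g_t)\le|\Omega(v)|+A\varepsilon_1\chi.$$
In all cases $\Delta_{\mathcal C}(v,g_t)\le A\chi$. Hence, by Lemma 3(c),
$$\Theta_{D_t}(v,g_t)\le\big(|\Omega(v)|+A\varepsilon_1\chi+A\chi\mathbf 1_{v\text{ not good}}\big)V_{D_t}(v,g_t^3)+O(q^{3/2}\chi^2\Sigma).$$
By (12) and (14), the second part of (11) has expectation at most $\big(A\varepsilon_1\bar\lambda(r)+O(q^{3/2})\big)\Sigma^2$. Choose $\varepsilon_1$ and then $q_0$, and integrate over $t$. ∎

**Proposition 9.** $\bar\lambda(L)\lesssim L^{-1/15}$.

*Proof.* Let $g^y$ be the function $g_1$ associated with the subcube $y+Q_r$, and let $g^*$ be the one associated with $Q_\rho$. For large $r$, with constants independent of $K$,
$$g^y(x)\lesssim\mathbf 1_{Q_\rho}(x)\big(1\vee|x-y|/r\big)^{-7/8},\qquad g^*\gtrsim M\mathbf 1_{Q_\rho}.$$
So $\sum_yg^y(x)^4\lesssim1$. By Hölder's inequality, $\sum_y\prod_{i=1}^4g^y(x_i)\lesssim1$. Since $V_{D_1}\ge0$ pointwise,
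$$\sum_yV_{D_1}\big((g^y)^4\big)\lesssim V_{D_1}(Q_\rho^4)\lesssim M^{-4}V_{D_1}\big((g^*)^4\big).$$

Take expectations, apply Lemma 8 on both sides, and divide by $K^3\Sigma(r)^2$. Since $\Sigma(\rho)/\Sigma(r)\to K^{3+\alpha}$, we obtain
$$\lambda(r)\le CK^{3-2\alpha}\lambda(Kr)+C_K\big(\varepsilon\bar\lambda(r)+q^{4/3}\big),$$
with $C$ independent of $K$. This is the mean-field growth inequality.

Since $\alpha>3/2$, we can fix $K$ and then $\varepsilon$ so that $\lambda(r)\le\frac12\bar\lambda(r)+C_Kq^{4/3}$. Take the supremum over $r\ge Lq^{-3}$. For small $q$ this gives
$$\bar\lambda(L)\le q\quad\Longrightarrow\quad\bar\lambda(Lq^{-3})\le q^{5/4}.$$
As $\lambda\to0$, we may start from some pair $(L_0,q_0)$ and iterate, with $q_{n+1}=q_n^{5/4}$ and $L_{n+1}=L_nq_n^{-3}$. Then $L_{n+1}\le L_0q_n^{-15}$, which proves the claim. ∎

### 7.2 Polynomial decay is impossible

**Lemma 10.** *For every $\kappa>0$ there are integers $K,j_0,r$ and constants $\varepsilon_0,c>0$ with the following property. Let $L=K^J$ with $J\ge j_0$, and let $|u-v|=r$. Suppose that $\delta_D(v,L)\le\varepsilon_0$ and*
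$$\delta_D(u,K^{j_0})\le\varepsilon_0,\qquad\operatorname{avg}_{B_{K^j}(u)}\delta_D(\cdot,2K^{j+1})\le\varepsilon_0\quad(j_0\le j\le J).\tag{15}$$
*Then*
$$\big\langle\sigma(B_L(u))\,\sigma(B_L(v));\sigma_u\sigma_v\big\rangle_D\ge cL^{-\kappa}\chi(L)^2.$$

*Proof.* The parameters are chosen in the order $\varepsilon_0,K,j_0,r$. Put $H=B_L(v)$. By switching, $\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle_D=W^{abuv,\emptyset}(u\not\leftrightarrow v)$. By factorisation, the covariance in the lemma is therefore at least
$$W^{vH}\big[G_{D\setminus\mathcal C}(u,B_L(u))\big].$$
The measure $W^{vH}$ has mass $G_D(v,H)\gtrsim\chi(L)$. Normalise it to a probability measure.

*With probability at least $1/2$, the set $D'=D\setminus\mathcal C$ satisfies (15) with $2\varepsilon_0$.* Apply Lemma 4 and Proposition 9 to $f=B_{3K^{j+1}}(u)$. The probability that the $j$-th average increases by more than $\varepsilon_0$ is at most $C_KK^{j/30}\exp(-c_KK^{j/30})$. These bounds sum to less than $1/4$ when $j_0$ is large. By Lemma 3(c), the mean of $\Delta_{\mathcal C}(u,B_{K^{j_0}}(u))$ is $O(s(r)K^{3j_0})$. Taking $r$ large handles the first condition in (15).

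*On this event, $G_{D'}(u,B_L(u))\gtrsim L^{-\kappa}\chi(L)$.* Let
$$A_j=\{x\in B_{K^j}(u):\delta_{D'}(x,2K^{j+1})\le\sqrt{\varepsilon_0}\}.$$
This set omits at most a fraction $2\sqrt{\varepsilon_0}$ of its ball. For small $\varepsilon_0$, (2) gives
$$G_{D'}(u,A_{j_0})\gtrsim\chi(K^{j_0}),\qquad G_{D'}(z,A_{j+1})\gtrsim\chi(K^{j+1})\quad(z\in A_j,\ j<J),$$
with constants independent of $K$.

Apply (1) in $D'$ with $b=u$ and $w=\tau\mathbf 1_{A_j}/\chi(K^j)$, where $\tau$ is a small constant. Summing over $a\in A_{j+1}$ gives
$$\frac{G_{D'}(u,A_{j+1})}{\chi(K^{j+1})}\ge c_1\frac{G_{D'}(u,A_j)}{\chi(K^j)},$$
with $c_1>0$ independent of $K$. Choose $K$ with $K^{-\kappa}\le c_1$ and iterate. ∎

We also need a finite-energy bound. If $O\subset D\cap B_r(u)$ is connected and contains $u,v$, then
$$\Delta_O(a,b)\ge c_r\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle_D.\tag{16}$$
To prove it, use the FK representation and condition on the edges touching $O$. The conditional probability of $a\leftrightarrow b$ is increasing in their states, and is at least $G_{D\setminus O}(a,b)$. With probability at least $2c_r$, all these edges are open. In that case, by Griffiths' inequality, the conditional probability is at least
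$$\langle\sigma_a\sigma_b\mid\sigma_u=\sigma_v\rangle_D\ge G_D(a,b)+\tfrac12\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle_D.$$
This proves (16).

**End of the proof of Theorem 2.** Apply Lemma 10 with $\kappa=1/40$, and let $L=K^J$ be large. Put $\phi=B_{3L}\setminus B_{2L}$ and $g=B_{3L}$. Consider $\mathcal C$ under $W^{\phi\phi}$ in $\Lambda$. Mark each point of $\mathcal C\cap B_L$ independently with probability
$$\pi=\frac{L^{-\kappa}}{L^3s(L)^2}.$$
We have $\pi\to0$ because $\alpha>3/2$.

For each marked $z$, choose a path $O_z\subset\mathcal C\cap B_r(z)$ from $z$ to a point $z'$ at distance $r$. Fix an ordering of the lattice, and let $D_z$ be $\Lambda$ with the paths of the earlier marked points removed. By Lemma 3(c) and telescoping,
$$V(g^4)\ge W^{\phi\phi}\,\mathbb E\sum_{z\text{ marked}}\big(G_{D_z}-G_{D_z\setminus O_z}\big)(g,g),\tag{17}$$
where $\mathbb E$ averages over the marks.

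Fix $z\in B_L$. By Lemma 3(a), the event that $z$ is marked has weight $\asymp\pi\chi(L)^2$. Condition on this event. By Lemma 3(b), another point $x$ is marked with probability $O(\pi G(z,x))$. By Lemma 3(a) and Cauchy–Schwarz, for every $a$ and $\ell$ the conditional mean of $\delta_{D_z}(a,\ell)$ is at most
$$C_r\pi\sum_{x\in B_L}G(z,x)G(a,x)\lesssim\pi L^3s(L)^2=L^{-\kappa}.$$
Here we used $\alpha>3/2$ again.

Take a union bound over the $O(\log L)$ conditions of Lemma 10 and the boundedly many possible values of $z'$. With conditional probability tending to one, the lemma applies to $(D_z,z,z')$. With conditional probability tending to one, there is also no other marked point within distance $2r$ of $z$, so that $O_z\subset D_z$.

On these events, (16) shows that the term of $z$ in (17) is at least $cL^{-\kappa}\chi(L)^2$. Summing over $z\in B_L$,
$$V(g^4)\gtrsim L^3\cdot\pi\chi(L)^2\cdot L^{-\kappa}\chi(L)^2=L^{-2\kappa}\Sigma(L)^2.$$
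Thus $\lambda(6L+1)\gtrsim L^{-1/20}$, contradicting Proposition 9.

Both ranges of $\alpha$ lead to a contradiction, so $\lambda(L)\not\to0$. This proves Theorem 2, and with it Theorem 1. ∎
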